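\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{conjecture}{Conjecture}
\newtheorem{bigtheorem}{Theorem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\tr}{\operatorname{tr}}

\title{Locally Naked Singularities for the Einstein Vacuum Equations:\\ Smooth Data and Critical Collapse}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct smooth, complete, asymptotically flat Cauchy data on $\R^3$ for the Einstein vacuum equations in $3+1$ dimensions whose evolution forms a locally naked singularity. The data lie on a threshold. They belong to a family which depends smoothly on an amplitude $A$, and the domain of dependence of a fixed ball is regular for $A<1$, is singular but free of trapped surfaces for $A=1$, and contains trapped spheres for $A>1$. For a natural class of wave profiles, the critical solution converges to a self-similar solution which does not depend on the profile, and the maximal curvature at the center grows like $(1-A)^{-4-2\sqrt2+o(1)}$ as $A\uparrow1$.

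The previously known naked singularities for these equations arise from data which are only $C^{1,\alpha}$. Our result is local: we do not show that the singularity can be seen from infinity.
\end{abstract}

\tableofcontents

\section{Introduction}

Solutions of the Einstein vacuum equations
\begin{equation}\label{EVE}
{\rm Ric}_{\mu\nu}(g)=0
\end{equation}
can become singular even when their initial data are smooth. Penrose's weak cosmic censorship conjecture \cite{Pen} asks that the singularities be hidden from distant observers. The only known mechanism which hides them is the formation of a trapped surface, and Christodoulou proposed the following local form of the conjecture. Recall that a terminal indecomposable past (TIP) is the past $I^-(c)$ of a future inextendible timelike curve $c$. Its \emph{trace} is the closure of its intersection with the initial hypersurface $\Sigma$.

\begin{conjecture}[Trapped Surface Conjecture \cite{Chr99}]\label{TSC}
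For generic asymptotically flat data the following holds. If a TIP has compact trace and $B\subset\Sigma$ is an open set containing the trace, then the domain of dependence $D^+(B)$ contains a closed trapped surface.
\end{conjecture}

Rodnianski and Shlapentokh-Rothman \cite{RSR,SR} constructed naked singularities for \eqref{EVE} in $3+1$ dimensions. Their metrics are only $C^{1,\alpha}$, with $\alpha$ small, across the past light cone of the singularity, and this roughness is already present in the data. It has remained open whether \emph{smooth} vacuum data can form a singularity which is not accompanied by trapped surfaces. Numerical work, beginning with \cite{Cho,AE}, suggests that one should look at the threshold of collapse. We show that such singularities do occur on a threshold. We first say precisely what we mean.

\begin{definition}\label{lndef}
Let $\mathcal M$ be the maximal future development of smooth vacuum data on $\Sigma$. A TIP $P$ is a \underline{first singularity} if its trace is compact and $P$ properly contains no other TIP. For a bounded open set $B\subset\Sigma$, we say that $D^+(B)$ contains a \underline{locally naked singularity} if
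\begin{enumerate}
\item $D^+(B)$ contains no closed trapped surface, and
\item there is a first singularity $P$, with trace contained in $B$, which is properly contained in the past of a timelike curve in $D^+(B)$.
\end{enumerate}
\end{definition}

In spherical or circular symmetry the second condition says that a null piece of the boundary emanates from the first singularity. Definition \ref{lndef} is thus a symmetry-free form of the definition used in \cite{CR}.

The free datum in our construction is a function of one variable.

\begin{definition}\label{profile}
A \underline{profile} is a function $f\in C^\infty(\R)$ with $f\ge0$, ${\rm supp}f\subset[0,1]$, $1\in{\rm supp}f$ and $\int f^2=1$. It has a \underline{standard edge} if, for $s<1$ close to $1$,
\[
f(s)=f_1(s)\exp\left(-(1-s)^{-a}\right),
\]
where $a>0$ and $f_1$ is smooth and positive near $s=1$.
\end{definition}

We write $\K=R_{\alpha\beta\mu\nu}R^{\alpha\beta\mu\nu}$ for the Kretschmann scalar.

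\begin{bigtheorem}\label{main}
Let $f$ be a profile and let $T$ be sufficiently large. There is a family $(\R^3,g_A,k_A)$, $A\in[0,2]$, of smooth complete vacuum data, depending smoothly on $A$, with the properties below. Here $B=\{|x|<T+4\}$, and $\Gamma$ is the timelike geodesic in $D^+(B)$ which leaves the origin normal to the initial hypersurface.
\begin{enumerate}
\item\label{m1} The data are asymptotically flat, with $\partial^j(g_A-\delta)=O(|x|^{-1-j})$ and $\partial^jk_A=O(|x|^{-2-j})$ for all $j$. They contain no closed trapped surface, and
\[
|g_A-\delta|+|\partial g_A|+|k_A|\le CT^{-1/2}\log T .
\]
\item\label{m2} If $A<1$, then $D^+(B)$ contains no closed trapped surface, and it embeds with compact closure in a smooth vacuum spacetime.
\item\label{m3} If $A=1$, then $D^+(B)$ contains a locally naked singularity $P=I^-(\Gamma)$. The geodesic $\Gamma$ has finite length, and $\K$ is unbounded along it.
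\item\label{m4} If $A>1$, then $D^+(B)$ contains trapped spheres of arbitrarily small area.
\end{enumerate}
If $f$ has a standard edge, then we also have:
\begin{enumerate}
\setcounter{enumi}{4}
\item\label{m5} For $A=1$, suitable rescalings of the metric about points of $\Gamma$ approaching the singularity converge in $C^\infty_{\rm loc}$ to the self-similar metric
\begin{equation}\label{gstar}
g_*=\omega^{\sqrt2}\left(\frac{\omega^2}{t^2-\rho^2}\left(-dt^2+d\rho^2\right)+\rho^2d\varphi^2\right)+\omega^{-\sqrt2}dz^2,\qquad \omega=\frac{|t|+\sqrt{t^2-\rho^2}}{2},
\end{equation}
on $\{0\le\rho<-t\}$. If $\tau$ is the proper time remaining on $\Gamma$, then $\tau^4\K\to72-48\sqrt2$.
\item\label{m6} As $A\uparrow1$,
\[
\sup_\Gamma\K=(1-A)^{-4-2\sqrt2+o(1)} .
\]
\end{enumerate}
\end{bigtheorem}

\begin{remark}
By \ref{m3}, the word ``generic'' cannot be removed from Conjecture \ref{TSC}, even for $C^\infty$ vacuum data in $3+1$ dimensions. By \ref{m4} and Cauchy stability, the critical data lie in the closure of an open set of data, with no symmetry, which form trapped surfaces in $D^+(B)$.
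\end{remark}

\begin{remark}\label{notproved}
The theorem describes $D^+(B)$ only. We do not prove that future null infinity is incomplete, and we do not exclude that an event horizon encloses the singularity. Whether smooth vacuum data in $3+1$ dimensions can form a \emph{globally} naked singularity is therefore not settled here. For the same reason, $A=1$ is the threshold for trapped surfaces in $D^+(B)$, and need not be the threshold for black hole formation.
\end{remark}

\begin{remark}
In $D^+(B)$ the metric is cylindrically symmetric. For $A=1$ the quotient has the following Penrose diagram, in coordinates introduced in Section \ref{outline}.
\begin{center}
\begin{tikzpicture}[scale=0.9]
\fill[lightgray] (0,0)--(0,-2)--(4,-2)--(1,1)--cycle;
\draw (0,0)--(0,-2) node[left,midway]{\footnotesize $\Gamma$};
\draw (0,-2)--(4,-2) node[below,midway]{\footnotesize $B$};
\draw (0,0)--(2,-2) node[sloped,above,midway]{\footnotesize $s=1$};
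\draw (4,-2)--(1,1);
\draw[dashed] (0,0)--(1,1) node[sloped,above,midway]{\footnotesize $u=u_*$};
\path[draw=black,fill=white] (0,0) circle (1/16);
\draw (-.1,0) node[left]{\footnotesize $\mathcal O$};
\end{tikzpicture}
\end{center}
The null boundary $\{u=u_*\}$ is collapsed, meaning that the area radius vanishes on it, as it does in \cite{CR}. The limit $g_*$ and the exponent in \ref{m6} are universal among our families. We claim no universality beyond them.
\end{remark}

\subsection{Naked Singularities and Critical Collapse}

Christodoulou \cite{Chr94} constructed naked singularities for the spherically symmetric Einstein-scalar-field system. The works \cite{RSR,SR} did so in vacuum, by means of a twisted self-similarity. These solutions are globally naked, which is more than we prove, but their data have limited regularity. Smooth data are known to form naked singularities for fluids \cite{GHJ}, which can become singular without gravity.

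Choptuik \cite{Cho} observed numerically that the threshold of collapse for a scalar field consists of self-similar singular solutions, with power law scaling nearby. Abrahams and Evans \cite{AE} reported similar behavior for axisymmetric gravitational waves. Later computations found approximate scaling in vacuum, but no single critical solution common to all families \cite{Bau,BGH}. As far as we know, Theorem \ref{main} is the first proof of threshold behavior of this type for asymptotically flat vacuum data.

\subsection{Comparison with the Solutions of Cicortas and Rodnianski}

The closest result is due to Cicortas and Rodnianski \cite{CR}, building on \cite{Cic}. They treat the circularly symmetric Einstein-scalar-field system in $2+1$ dimensions with negative cosmological constant. They construct locally naked singularities on the threshold between non-collapse and trapped surface formation, from $C^3$ characteristic data on a finite cone. Statements \ref{m2}--\ref{m4} follow their local formulation of critical collapse.

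Theorem \ref{main} goes further in three respects. It concerns the vacuum equations in the physical dimension. Its data are $C^\infty$, complete and asymptotically flat. And it determines the curvature scaling law. On the other hand, their equations are nonlinear after reduction, while our reduced problem is essentially linear.

\subsection{Connections to Self-Similar Einstein--Rosen Waves}

We use the cylindrical waves of Einstein and Rosen \cite{ER}. Their energy and their behavior at null infinity were studied in \cite{Tho,ABS}. They remain regular when the initial cylinders are untrapped \cite{BCM}, and our critical solutions lie on the edge of that regime.

After reduction, these waves solve the $2+1$ dimensional Einstein-scalar-field system. Self-similar solutions of that system were found by Garfinkle \cite{Gar}; see also \cite{CF}. Their cylindrical counterparts were studied in \cite{HNN}, and with a scalar field in \cite{Wang}. The metric $g_*$ is the member $\kappa=-1/\sqrt2$ of the family in \cite[Section IV]{HNN}. When a singular solution of this family continues analytically across the past light cone, trapped cylinders lie beyond the cone. One can instead continue it by a plane wave. This is the ``null continuation'' of \cite{JGC}, and it has finite regularity. None of these solutions is asymptotically flat.

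We keep the null continuation but give up exact self-similarity, which is what allows smooth data. We then have to show that the singularity has a compact past, that this past embeds in untrapped asymptotically flat data, and that the supercritical solutions contain \emph{closed} trapped surfaces. For the embedding we use the conic solution operators of Mao and Tao \cite{MT}.

\section{Preliminaries}

\subsection{Equations of the Double-Null Foliation}

Let $\varphi\in\R/2\pi\mathbb Z$ and $z\in\R$, and consider
\begin{equation}\label{metric}
g=e^{-2\psi}\left(-\Omega^2\,du\,ds+\rho^2d\varphi^2\right)+e^{2\psi}dz^2,
\end{equation}
where $\psi,\Omega,\rho$ are functions of $(u,s)$. The equations \eqref{EVE} are equivalent to $\rho_{us}=0$ together with
\begin{gather}
2\rho\psi_{us}+\rho_u\psi_s+\rho_s\psi_u=0,\label{wave}\\
\partial_u\left(\Omega^{-2}\rho_u\right)=-2\rho\Omega^{-2}\psi_u^2,\qquad \partial_s\left(\Omega^{-2}\rho_s\right)=-2\rho\Omega^{-2}\psi_s^2,\label{ray}\\
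\partial_u\partial_s\log\Omega^2=-2\psi_u\psi_s\label{lapse}
\end{gather}
(see \cite[(2.4)--(2.8)]{HNN}). We always take $\rho=\frac12(v(s)-u)$ for some function $v$, and we put $t=\frac12(v+u)$. Where $v'\neq0$ we set $e^{2\gamma}=\Omega^2/|v'|$. Then
\begin{equation}\label{ERform}
g=e^{-2\psi}\left(\pm e^{2\gamma}\left(-dt^2+d\rho^2\right)+\rho^2d\varphi^2\right)+e^{2\psi}dz^2,
\end{equation}
where $\pm$ is the sign of $v'$, and
\begin{equation}\label{EReq}
\psi_{tt}=\psi_{\rho\rho}+\rho^{-1}\psi_\rho,\qquad\gamma_\rho=\rho\left(\psi_t^2+\psi_\rho^2\right),\qquad\gamma_t=2\rho\psi_t\psi_\rho .
\end{equation}

\subsection{The Cauchy Problem}\label{cauchy}

We use the following standard facts \cite{CBG,ON}. Developments are future developments and include $\Sigma$.
\begin{enumerate}
\item Smooth vacuum data on $\Sigma$ have a maximal development $\mathcal M$. Any development of the data on an open set $B\subset\Sigma$ embeds isometrically in $D^+(B)\subset\mathcal M$ as a relatively open set, and the embedding maps causal pasts onto causal pasts.
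\item For $q$ in a development, $J^-(q)$ is compact, and $q\in D^+(B)$ if and only if $J^-(q)\cap\Sigma\subset B$. If $q\notin\Sigma$, then $J^-(q)\cap\Sigma$ is the closure of $I^-(q)\cap\Sigma$.
\item In a spacetime with a time function, a causal curve which stays in a compact set has an endpoint.
\end{enumerate}
A closed spacelike surface is \emph{trapped} if both of its future null expansions are negative everywhere. Implied constants may depend on $f$ and on the number of derivatives, but not on $A$ or $T$.

\section{The Threshold and an Outline of the Proof}\label{outline}

We send in from past null infinity a pulse with $\sqrt\rho\,\psi_s\to\frac12Af(s)$, and we normalize $\Omega\to1$ there. The second equation of \eqref{ray} then forces
\begin{equation}\label{vdef}
v''=-A^2f^2,\qquad v(s)=s\quad\text{for }s\le0 .
\end{equation}
We take \eqref{vdef} as the definition of $v$. The function $v$ is concave, $v(s)\le s$, and
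\[
v'(s)=1-A^2\qquad\text{for }s\ge1 .
\]
The outgoing expansion of the cylinders is $\rho_s/\rho=v'/(2\rho)$. So the cylinders behind the pulse are untrapped for $A<1$, marginally trapped for $A=1$, and trapped for $A>1$. Let $s_*$ be the first zero of $v'$, so that $s_*=\infty$, $s_*=1$ and $s_*<1$ in these three cases. For $A=1$ we write $u_*=v(1)$.

In Section \ref{cyl} we solve the equations explicitly. The sign of $f$ gives $\psi\ge0$, so the $z$-direction is stretched, and the equations give $\Omega\le1$. These two inequalities confine the past of the singularity to a compact part of the data. In Section \ref{regimes} we analyze the three regimes, and in Section \ref{scal} we prove self-similarity and scaling.

At time $-T$, the part of the pulse which can influence the singularity is a ring of radius $T$, height $O(T^{1/2})$, thickness $O(1)$ and amplitude $O(T^{-1/2})$. In Section \ref{data} we use this smallness to embed it in asymptotically flat data. We conclude in Section \ref{end}.

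\section{The Cylindrical Solutions}\label{cyl}

Let $M_A$ be the set $\{u<v(s)\}\times(\R/2\pi\mathbb Z)\times\R$ together with the axis $\{u=v(s),\ s<s_*\}$. On $\{s<s_*\}$ we use $(t,\rho\cos\varphi,\rho\sin\varphi,z)$ as smooth coordinates. The time orientation is that of increasing $u$ and $s$.

For $u<\min(v,w)$ define the kernel
\begin{equation}\label{G}
G(u,v,w)=\frac{\sqrt2}{\pi}\int_0^\pi\left(v\cos^2\tfrac\theta2+w\sin^2\tfrac\theta2-u\right)^{-1/2}d\theta,
\end{equation}
and for $w<u\le v$ put $G(u,v,w)=G(w,v,u)$. Whenever $w<v$ and $w\ne u$, a change of variables gives
\begin{equation}\label{G2}
G=\frac{\sqrt2}{\pi}\int_{\max(u,w)}^v\frac{d\xi}{\sqrt{(\xi-u)(\xi-w)(v-\xi)}}=\frac{\sqrt2}\pi\int_0^\pi(t+\rho\cos\theta-w)_+^{-1/2}\,d\theta .
\end{equation}
The singularity at $w=u$ is logarithmic. We set
\begin{equation}\label{psidef}
\psi(u,s)=\frac A2\int_{-\infty}^sf(\sigma)\,G\big(u,v(s),v(\sigma)\big)\,d\sigma,\qquad\Omega^2(u,s)=\exp\left(-\int_{-\infty}^u4\rho\psi_u^2\,du'\right).
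\end{equation}
For $s<s_*$, \eqref{G2} and Fubini's theorem give
\begin{equation}\label{F}
\psi=\frac1\pi\int_0^\pi F(t+\rho\cos\theta)\,d\theta,\qquad F(t)=\frac1{\sqrt2}\int_{-\infty}^t\frac{N(w)\,dw}{\sqrt{t-w}},\qquad N(v(s))=\frac{Af(s)}{v'(s)} .
\end{equation}
The function $F$ is smooth for $t<\sup v$, and it is the value of $\psi$ on the axis.

\begin{proposition}\label{exist}
The metric \eqref{metric} is a smooth vacuum metric on $M_A$. It is the Minkowski metric for $s\le0$, and
\begin{equation}\label{signs}
\psi\ge0,\qquad0<\Omega\le1 .
\end{equation}
For $s$ in a bounded set and $u\to-\infty$, the functions $\psi$ and $\Omega$ are smooth also in $A$, and
\begin{equation}\label{far}
|\partial_u^j\partial_s^l\psi|\lesssim|u|^{-\frac12-j},\qquad|\partial_u^j\partial_s^l\log\Omega|\lesssim|u|^{-1-j},\qquad\psi_s=\frac{Af(s)}{2\sqrt\rho}+O\big(|u|^{-\frac32}\big).
\end{equation}
\end{proposition}

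\begin{proof}
\emph{The wave equation.} For any function $F$, the average in \eqref{F} is a superposition of plane waves in $\R^{1+2}$. It therefore solves the first equation of \eqref{EReq}, and it is smooth, including on the axis, if $F$ is smooth. By \eqref{G2}, it follows that
\begin{equation}\label{EPD}
2(v-u)G_{uv}+G_u-G_v=0
\end{equation}
for $u<w<v$. By \eqref{G}, $G$ is analytic on the connected set $\{u<\min(v,w)\}$, so \eqref{EPD} holds on all of this set. Also $G(u,v,v)=\rho^{-1/2}$.

Fix $(u_0,s_0)$ with $u_0<v(s_0)$, and let $s_1$ be the smallest solution of $v(s_1)=u_0$. By concavity, $v'(s_1)>0$ and $v>u_0$ on $(s_1,s_0]$. Choose $\eta>0$ so that $v'>0$ up to $s_1+2\eta$ and $v(s_1+2\eta)<v(s_0)$. Split $f=f^\flat+f^\sharp$ smoothly, with $f^\flat$ supported in $\{\sigma\le s_1+2\eta\}$ and $f^\sharp$ in $\{\sigma\ge s_1+\eta\}$.

Near $(u_0,s_0)$, the contribution of $f^\flat$ to $\psi$ has the form \eqref{F} with a smooth $F$. It is thus a smooth solution of \eqref{wave}. The contribution $\psi^\sharp$ of $f^\sharp$ involves only the analytic branch \eqref{G}. It is smooth, and
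\[
\psi^\sharp_s=\frac A2\left(f^\sharp\rho^{-\frac12}+v'\int^sf^\sharp G_v\right),\qquad\psi^\sharp_{us}=\frac A2\left(\frac14f^\sharp\rho^{-\frac32}+v'\int^sf^\sharp G_{uv}\right).
\]
When we insert these in \eqref{wave}, the terms without an integral cancel, and the integrals cancel by \eqref{EPD}. So $\psi$ is a smooth solution of \eqref{wave}. The bounds \eqref{far} follow by differentiating \eqref{G}. They show that $\Omega$ is well defined and smooth, and \eqref{signs} is then clear.

\emph{The remaining equations.} The first equation of \eqref{ray} holds by the definition of $\Omega$. By \eqref{wave} we have $\partial_s(4\rho\psi_u^2)=2\psi_u\psi_s$, which gives \eqref{lapse}. By \eqref{wave} and \eqref{lapse}, the quantity
\[
\rho_{ss}-\rho_s\,\partial_s\log\Omega^2+2\rho\psi_s^2
\]
does not depend on $u$. By \eqref{far}, its limit as $u\to-\infty$ is $\frac12(v''+A^2f^2)=0$. This is the second equation of \eqref{ray}.

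\emph{The axis.} In $\{s<s_*\}$ the equations \eqref{EReq} hold. They show that $\gamma$ is constant along the axis, and $\gamma=0$ for $s\le0$. Hence
\begin{equation}\label{gam}
\gamma=\int_0^\rho\rho'\left(\psi_t^2+\psi_\rho^2\right)d\rho' .
\end{equation}
So $\gamma/\rho^2$ is smooth in Cartesian coordinates, and therefore so is \eqref{ERform}.
\end{proof}

For large $T$ let $\Sigma=\{u+s=-2T\}$. This is a spacelike hypersurface. We identify it with $\R^3$ through the cylindrical coordinates $(r,\varphi,z)$, where $r=s+T$. Let $B=\{r^2+z^2<(T+4)^2\}$, and let $\mathcal D_A$ be the domain of dependence $D^+(B)$ taken in $M_A$.

\begin{lemma}\label{causal}
If $q\in J^-(p)$, then $u_q\le u_p$, $s_q\le s_p$ and
\begin{equation}\label{cone}
|z_p-z_q|^2\le(u_p-u_q)(s_p-s_q).
\end{equation}
The region $\{u+s\ge-2T\}$ is a development of $\Sigma$, and
\begin{equation}\label{sandwich}
\{u+s\ge-2T,\ s\le2,\ |z|\le1\}\subset\mathcal D_A\subset\{s<4,\ |z|<T+4\}.
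\end{equation}
\end{lemma}

\begin{proof}
Along a future directed causal curve, $u$ and $s$ are non-decreasing and $u+s$ is increasing. By \eqref{signs},
\[
dz^2\le e^{-4\psi}\Omega^2\,du\,ds\le du\,ds .
\]
The Cauchy--Schwarz inequality gives \eqref{cone}.

Along a past directed causal curve which stays in $\{u+s>-2T\}$, the functions $u,s,z$ converge. If the limit of $s$ is at least $s_*$, then $\rho$ is non-decreasing toward the past and stays away from $0$. If the limit is less than $s_*$, then the curve ends in a region where the axis belongs to $M_A$. In both cases it has an endpoint. So every past inextendible causal curve reaches $\Sigma$.

Let $p$ lie in the first set of \eqref{sandwich}, so that $u_p\le s_p\le2$. For $q\in J^-(p)\cap\Sigma$, \eqref{cone} gives $|z_q|\le1+\sqrt{(T+2)^2-r_q^2}$. Hence $r_q^2+z_q^2\le(T+3)^2$, which proves the first inclusion. For the second, follow a null curve of constant $(s,\varphi,z)$ back to $\Sigma$.
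\end{proof}

\section{The Three Regimes}\label{regimes}

\subsection{Absence of Trapped Surfaces}

\begin{proposition}\label{notrap}
If $A\le1$, then $M_A$ contains no closed trapped surface.
\end{proposition}

\begin{proof}
Let $S$ be a closed spacelike surface, and let $p$ be a minimum of $u$ on $S$.

Suppose first that $p$ is on the axis. The axis is a timelike surface, so some $X\in T_pS$ is not tangent to it. The one-sided derivatives of $u=t-\rho$ along $X$ and $-X$ have negative sum. This contradicts minimality.

So $u$ is smooth near $p$, and $\ell=-\nabla u$ is a future null normal to $S$ at $p$. The expansion of the hypersurface $\{u=u_p\}$ along $\ell$ is $\ell(\log\rho)$, which is non-negative because $v'\ge0$. If $\theta_\ell$ is the expansion of $S$ along $\ell$, then at $p$
\[
0\le\Delta_Su=\theta_\ell-\ell(\log\rho).
\]
Thus $\theta_\ell\ge0$ at $p$.
\end{proof}

\subsection{The Singularity at the Threshold}

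Let $\Gamma_{z_0}$ be the line $\{z=z_0\}$ on the axis. It is a geodesic, since it is the fixed set of a group of isometries. Its proper time element is $e^{-F}dt$.

\begin{lemma}\label{Kaxis}
On the axis,
\begin{equation}\label{K}
\K=3\left(\partial_t^2e^{2F}\right)^2=12e^{4F}\left(F''+2(F')^2\right)^2 .
\end{equation}
\end{lemma}

\begin{proof}
At a point of the axis, the isotropy group contains the rotations in $\varphi$ and the spatial inversion. So the magnetic part of the Weyl tensor vanishes. The electric part has eigenvalues $(E,-E/2,-E/2)$, with $E$ belonging to $\partial_z$, and $\K=8\cdot\frac32E^2$. The Killing field $\partial_z$ is a Jacobi field of length $e^F$ whose direction is parallel. Hence
\[
|E|=e^{-F}\left|(e^F\partial_t)^2e^F\right|=\tfrac12\left|\partial_t^2e^{2F}\right| .\qedhere
\]
\end{proof}

\begin{proposition}\label{blow}
Let $A=1$. Each $\Gamma_{z_0}$ has finite length to the future, and $\K$ is unbounded along it.
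\end{proposition}

\begin{proof}
The length is finite because $F\ge0$ and $t<u_*$. Suppose that $\K$ is bounded. By \eqref{K}, $\partial_te^{2F}$ is bounded on $(-\infty,u_*)$, and so is $F'$, since $F\ge0$. By \eqref{F}, $\psi_t$ and $\psi_\rho$ are bounded on $\{s<1\}$. By \eqref{gam}, $\gamma$ is then bounded on $\{u=-1,\ 0\le s<1\}$. But $e^{2\gamma}=\Omega^2/v'$, where $\Omega$ is smooth and positive at $(u,s)=(-1,1)$ and $v'(1)=0$. This is a contradiction.
\end{proof}

\begin{lemma}\label{pasts}
Let $A=1$, and let $c$ be a future directed timelike curve along which $(u,s,z)\to(u_*,s_0,z_0)$, with $s_0\ge1$. Then $\Gamma_{z_0}\subset I^-(c)$.
\end{lemma}

\begin{proof}
A point $(u,s,\varphi,z)$ of $c$ is reached by an outgoing radial null ray from the point $(t,z)=(u,z)$ of the axis. Fix $t_0<t_1<u_*$. Late on $c$ we have $u>t_1$, and $z$ is so close to $z_0$ that $(t_1,z)$ lies in the timelike future of $(t_0,z_0)$. So $(t_0,z_0)\in I^-(c)$.
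\end{proof}

\subsection{Trapped Spheres Above the Threshold}

Trapped cylinders are not closed surfaces. We find closed ones close to the spacelike singularity which forms for $A>1$.

\begin{proposition}\label{trap}
If $A>1$, then $\mathcal D_A$ contains trapped spheres of arbitrarily small area.
\end{proposition}

\begin{proof}
In $\{1<s<2\}$ we have $v'<0$. So $\rho$ is a time function, decreasing to the future, and \eqref{ERform} holds with the minus sign. Let $t_0=v(3/2)$. For small $\eta>0$, the set $\{0<\rho\le\eta,\ |t-t_0|\le\rho+\eta\}$ lies in this region.

\emph{Asymptotics.} We use the standard energy argument for polarized Gowdy spacetimes (compare \cite{IM}). By \eqref{EReq}, for each $j$ the quantity
\[
\rho^2\int_{|t-t_0|\le\rho+\eta}\left((\partial_t^j\psi_\rho)^2+(\partial_t^{j+1}\psi)^2\right)dt
\]
is non-decreasing in $\rho$, so it stays bounded as $\rho\to0$. By Sobolev embedding, $\partial_t^j\psi_\rho=O(\rho^{-1})$ for $|t-t_0|\le\eta$. Hence $\partial_t^j\psi=O(|\log\rho|)$. Since $(\rho\psi_\rho)_\rho=\rho\psi_{tt}$, there is a continuous function $p(t)$ such that, uniformly as $\rho\to0$,
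\begin{equation}\label{gowdy}
\rho\psi_\rho\to p(t),\qquad\rho\psi_t\to0,\qquad\rho\gamma_\rho\to p(t)^2,\qquad\rho\gamma_t\to0 .
\end{equation}

We claim that $p:=p(t_0)<0$. The profile does not vanish identically on $(s_*,1)$, and $v(\sigma)\ge v(1)>t_0$ there. For such $\sigma$, \eqref{G} gives $G(t_0-\rho,t_0+\rho,v(\sigma))\ge c\log(1/\rho)$ with $c>0$. Since $G>0$ everywhere, it follows that $\psi\ge c'\log(1/\rho)$ at $t=t_0$, with $c'>0$. This proves the claim.

\emph{Rescaling.} Let $\psi_\lambda,\gamma_\lambda$ be the values of $\psi,\gamma$ at $(\rho,t)=(\lambda,t_0)$. By \eqref{gowdy}, $\gamma_\lambda\to-\infty$ as $\lambda\to0$. Put
\[
\rho=\lambda\rho',\qquad t=t_0+\lambda t',\qquad\varphi=e^{\gamma_\lambda}\varphi',\qquad z=\lambda e^{\gamma_\lambda-2\psi_\lambda}z' .
\]
For small $\lambda$, any fixed compact set in the primed coordinates embeds in the first set of \eqref{sandwich}. By \eqref{gowdy}, the metrics $\lambda^{-2}e^{2\psi_\lambda-2\gamma_\lambda}g$ converge in $C^1_{\rm loc}$ to the Kasner metric
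\[
(\rho')^{2p^2-2p}\left(-d\rho'^2+dt'^2\right)+(\rho')^{2-2p}d\varphi'^2+(\rho')^{2p}dz'^2 .
\]
Its slice $\{\rho'=1\}$ is Euclidean $\R^3$, with future second fundamental form $-{\rm diag}(p^2-p,\,1-p,\,p)$. Because $p<0$, the trace of this form on any $2$-plane is at most $-\min(1,p^2)$. So a round sphere of radius larger than $2/\min(1,p^2)$ is trapped. This is an open condition in $C^1$, so the same sphere is trapped for $g$ when $\lambda$ is small. Its area is $O(\lambda^2e^{2\gamma_\lambda-2\psi_\lambda})$, which tends to $0$.
\end{proof}

\section{Self-Similarity and the Scaling Law}\label{scal}

In this section $f$ has a standard edge. For $s<1$ put
\[
q(s)=\int_s^1f^2,\qquad Q(s)=\int_s^1q,
\]
and for $s$ near $1$ put $b=-(\log f^2)'=2a(1-s)^{-a-1}+O(1)$. Define a smooth bounded function $Z$ on $(0,\infty)$, vanishing for large argument, by $Z(Q)=f\sqrt Q/q$.

\begin{lemma}\label{edge}
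As $s\uparrow1$ we have $q\sim f^2/b$ and $Q\sim q/b$. As $y\to0$ we have $Z(y)\to1$, and $(y\partial_y)^jZ\to0$ for $j\ge1$.
\end{lemma}

\begin{proof}
Let $\beta=b'/b^2$, $X=bQ/q$ and $Y=f^2/(bq)$. Then $(b^{-1}\partial_s)^j\beta\to0$ for all $j\ge0$. Since $(f^2/b)'=-f^2(1+\beta)$ and $(q/b)'=-q(Y+\beta)$, l'H\^opital's rule gives $Y\to1$, and then $X\to1$. Next,
\[
b^{-1}X'=XY-1+\beta X,\qquad b^{-1}Y'=Y(Y-1-\beta).
\]
By induction, all $b^{-1}\partial_s$ derivatives of $X$ and $Y$ tend to $0$. Finally $Z=\sqrt{XY}$, and $-y\partial_y=Xb^{-1}\partial_s$ when $y=Q$.
\end{proof}

\subsection{The Critical Solution}

\begin{proposition}\label{selfsim}
Statement \ref{m5} of Theorem \ref{main} holds in $M_1$, with $\Gamma=\Gamma_0$.
\end{proposition}

\begin{proof}
For $A=1$ we have $v'=q$ and $u_*-v=Q$. So \eqref{F} reads
\[
\sqrt2\,F(u_*-x)=\int_x^\infty\frac{Z(y)\,dy}{\sqrt{y(y-x)}}=\int_x^\infty Z(y)\frac{dy}y+\int_1^\infty Z(x\xi)\left(\frac1{\sqrt{\xi(\xi-1)}}-\frac1\xi\right)d\xi .
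\]
The last bracket is integrable. By Lemma \ref{edge} and dominated convergence, as $x\to0$,
\begin{equation}\label{Fas}
x\partial_xF(u_*-x)\to-\tfrac1{\sqrt2},\qquad(x\partial_x)^jF(u_*-x)\to0\quad(j\ge2).
\end{equation}
Let $F_\lambda=F(u_*-\lambda)$. Then $F(u_*-\lambda x)-F_\lambda\to-\frac1{\sqrt2}\log x$ in $C^\infty_{\rm loc}(0,\infty)$ as $\lambda\to0$.

Replace $(t,\rho,z)$ by $(u_*+\lambda t,\lambda\rho,\lambda e^{-2F_\lambda}z)$. For $\rho<-t$ we have $\frac1\pi\int_0^\pi\log|t+\rho\cos\theta|\,d\theta=\log\omega$. So \eqref{F} and \eqref{gam} give
\[
\psi-F_\lambda\to-\tfrac1{\sqrt2}\log\omega,\qquad e^{2\gamma}\to\frac{\omega^2}{t^2-\rho^2},
\]
smoothly on compact subsets of $\{\rho<-t\}$, including the axis. Hence $\lambda^{-2}e^{2F_\lambda}g\to g_*$. The map $(t,\rho,z)\mapsto(\lambda t,\lambda\rho,\lambda^{1+\sqrt2}z)$ multiplies $g_*$ by $\lambda^{2+\sqrt2}$, so $g_*$ is self-similar.

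By \eqref{K} and \eqref{Fas}, $\K\sim3(2+\sqrt2)^2e^{4F}x^{-4}$. By l'H\^opital's rule, $\tau\sim2xe^{-F}/(2+\sqrt2)$. Thus $\tau^4\K\to48/(2+\sqrt2)^2=72-48\sqrt2$.
\end{proof}

\subsection{The Subcritical Solutions}

\begin{proposition}\label{scaling}
Let $\mu=1-A^2\downarrow0$. Then $\K\le\mu^{-4-2\sqrt2+o(1)}$ on the whole axis, and $\K\ge\mu^{-4-2\sqrt2+o(1)}$ at some point of $\Gamma_0\cap\{0<s<1\}$.
\end{proposition}

\begin{proof}
For $s\le1$ we have $v'=\mu+A^2q$. Define $s_\mu$ by $q(s_\mu)=\mu$, and put $\ell=Q(s_\mu)$. By Lemma \ref{edge},
\[
\ell\asymp\mu/b(s_\mu)=\mu^{1+o(1)} .
\]
We regard $N$ as a function of $y=v(s_\mu)-v(s)$, and $F$ as a function of $x=v(s_\mu)-t$. Then
\[
F=\frac1{\sqrt2}\int_x^\infty N(y)(y-x)^{-1/2}\,dy .
\]

\emph{Derivatives.} We claim that
\begin{equation}\label{Nb}
|\partial_y^jN|\lesssim(\ell+|y|)^{-\frac12-j},\qquad j=0,1,2 .
\end{equation}
This is clear for $s$ away from $1$, and $N=0$ for $s\ge1$. For $s<1$ near $1$ we have $|\partial_s^jf|\lesssim b^jf$ and $|\partial_s^jv'|\lesssim b^jv'$. Therefore
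\[
|\partial_y^jN|\lesssim b^jf/(v')^{j+1} .
\]
If $s\le s_\mu$, then $v'\asymp q$ and $\ell+y\asymp Q$, and the right side is $\asymp Q^{-1/2-j}$. If $s\ge s_\mu$, then $v'\asymp\mu$ and $|y|\asymp\mu(s-s_\mu)$, while $\partial_s\log(b^jf)\le-b(s_\mu)/8$. The right side is then $\lesssim\ell^{-1/2-j}e^{-c|y|/\ell}$. This proves \eqref{Nb}. Moving the derivatives onto $N$ in the convolution, we obtain for all $x$
\begin{equation}\label{Fder}
|F'|\lesssim\ell^{-1},\qquad|F''|\lesssim\ell^{-2} .
\end{equation}

\emph{Size.} Fix $\eta\in(0,\frac14)$, and note that $\ell^{1-\eta}\gg\mu$. In particular $N=0$ for $y<-\ell^{1-\eta}$. Suppose that $y\ge\ell^{1-\eta}$ and $s\ge0$. Then $q\ge Q\gg\mu$, so
\[
v'=(1+o(1))q,\qquad y=A^2(Q-\ell)+\mu(s_\mu-s)=(1+o(1))Q .
\]
Hence $N=(1+o(1))Z(Q)y^{-1/2}$, uniformly in this range. By Lemma \ref{edge},
\begin{equation}\label{Fsize}
F=\left(\tfrac1{\sqrt2}+o(1)\right)\log\tfrac1x\qquad\text{for }\ell^{1-\eta}\le x\le\ell^{1/2} .
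\end{equation}
Moreover, for every $x$, the range $y\ge\ell^{1-\eta}$ contributes at most $(\frac1{\sqrt2}+o(1))\log\frac1\ell$ to $F$. By \eqref{Nb}, the range $|y|\le\ell^{1-\eta}$ contributes at most $C(1+\eta\log\frac1\ell)$. Since $\eta$ is arbitrary, $e^{4F}\le\ell^{-2\sqrt2+o(1)}$. Together with \eqref{K} and \eqref{Fder}, this proves the upper bound.

For the lower bound, let $\mathcal E=e^{2F}>0$, $x_1=\ell^{1-\eta}$ and $x_0=\ell^{1-2\eta}$. By \eqref{Fsize},
\[
x_0^2\sup_{[x_1,2x_0]}|\mathcal E''|\ge\mathcal E(x_1)-2\mathcal E(x_0)+\mathcal E(2x_0-x_1)\ge\ell^{-\sqrt2(1-\eta)+o(1)} .
\]
By \eqref{K}, $\K\ge\ell^{-4-2\sqrt2+C\eta+o(1)}$ somewhere in this interval. Now let $\eta\to0$.
\end{proof}

\section{Setting up the Asymptotically Flat Initial Data}\label{data}

Let $(\bar g,\bar k)$ be the data which $M_A$ induces on $\Sigma\cong\R^3$.

\begin{proposition}\label{glue}
For large $T$ there are vacuum data $(\R^3,g_A,k_A)$, smooth in $(A,x)$, which equal $(\bar g,\bar k)$ on $B$ and satisfy statement \ref{m1} of Theorem \ref{main}.
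\end{proposition}

The proof occupies this section. We write $\epsilon=T^{-1/2}$ and $L=\log T$.

\subsection{The Constraint Equations and the Approximate Solution}

In Cartesian coordinates we use the Landau--Lifshitz variables
\[
H^{ij}=(\det g)g^{ij}-\delta^{ij},\qquad\pi^{ij}=k^{ij}-(\tr k)g^{ij},
\]
and we put $W=(\partial H,\pi)$. For small $H$, the pair $(H,\pi)$ determines $(g,k)$ smoothly. The second derivative terms of $(\det g)R(g)$ are exactly those of $-\partial_i\partial_jH^{ij}$. So the constraint equations take the semilinear form
\begin{equation}\label{con}
\mathcal C(H,\pi):=\left(\partial_i\partial_jH^{ij},\ \partial_j\pi^{ij}\right)=\mathcal Q(H,\pi),
\end{equation}
where $\mathcal Q$ is a quadratic form in $W$ whose coefficients are smooth functions of $H$.

The data $(\bar g,\bar k)$ are trivial for $r\le T$. In the Euclidean orthonormal frame $(e_r,e_\varphi,e_z)$ both tensors are diagonal, and
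\[
\bar g={\rm diag}\left(e^{-2\psi}\Omega^2,\ e^{-2\psi}\rho^2/r^2,\ e^{2\psi}\right),\qquad\rho=r+\tfrac12(v(s)-s).
\]
The future unit normal to $\Sigma$ is $n=e^\psi\Omega^{-1}(\partial_u+\partial_s)$. By \eqref{far}, the following bounds hold for $T\le r\le T+6$, and so do the same bounds for all $r$-derivatives:
\begin{equation}\label{ring}
\bar H,\ \bar\pi=O(\epsilon),\qquad\bar H^{rr}=\frac{\rho^2}{r^2}-1=O(\epsilon^2),\qquad\bar\pi^{rr}=-\bar g^{rr}\,n(\log\rho)=O(\epsilon^2).
\end{equation}

Let $\chi_1$ equal $1$ on $(-\infty,5]$ and $0$ on $[6,\infty)$. Let $\chi_2$ equal $1$ on $[-3,3]$ and be supported in $[-4,4]$. Put
\[
(H_0,\pi_0)=\chi_1(r-T)\,\chi_2(\epsilon z)\,(\bar H,\bar\pi).
\]
This equals $(\bar H,\bar\pi)$ on $B$, because $z^2<8T+16\le9T$ on $B\cap\{r\ge T\}$. It is supported in
\[
\Lambda=\{T\le r\le T+6,\ |z|\le4T^{1/2}\}.
\]
Each term of $\mathcal C(H_0,\pi_0)$ contains a $z$-derivative, which gains a factor $\epsilon$, or a factor $r^{-1}$, or an $rr$-component. So by \eqref{ring},
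\begin{equation}\label{err}
|\mathcal C(H_0,\pi_0)|+|\mathcal Q(H_0,\pi_0)|\lesssim\epsilon^2\,\mathbf 1_\Lambda .
\end{equation}

\subsection{The Solution Operator}

We recall the operator of \cite{MT}. Take a finite smooth partition of unity $\{\zeta_\alpha\}$ on $\mathbb S^2$, and smooth functions $\kappa_\alpha$ on $\mathbb S^2$ of integral $1$, such that $\zeta_\alpha$ and $\kappa_\alpha$ are supported in a common cap of angular radius less than $\pi/4$. Extend them homogeneously of degree $0$, and put
\[
K_\alpha^{ij}(y)=\kappa_\alpha(y)\frac{y^iy^j}{|y|^3},\qquad\widetilde K^{ij}_{\alpha,k}=\delta^i_k\partial_lK_\alpha^{lj}+\delta^j_k\partial_lK_\alpha^{li}-\partial_kK_\alpha^{ij} .
\]
Then $\partial_jK_\alpha^{ij}=\kappa_\alpha y^i/|y|^3$, whose divergence is the Dirac mass $\delta_0$. Hence $\partial_i\partial_jK_\alpha^{ij}=\delta_0$ and $\partial_j\widetilde K^{ij}_{\alpha,k}=\delta^i_k\delta_0$. For $h=(h^0,h^k)$ vanishing on $B$, define
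\[
\mathcal Sh=\sum_\alpha\left(K_\alpha*(\zeta_\alpha h^0),\ \widetilde K_{\alpha,k}*(\zeta_\alpha h^k)\right).
\]
Then $\mathcal C\mathcal Sh=h$. Also $\mathcal Sh$ vanishes on $B$, because $|x+y|\ge|x|$ when $x$ and $y$ point into the same cap. For $(H,\pi)=\mathcal Sh$ we have
\[
|H|\lesssim I_1|h|,\qquad|W|\lesssim I_2|h|,\qquad\text{where}\quad I_jh(x)=\int|x-y|^{-j}h(y)\,dy .
\]

Let $d(x)$ be the distance from $x$ to the circle $\{r=T,\ z=0\}$. Define the weights
\[
m=\frac{\epsilon}{(T^{1/2}+d)(1+d/T)},\qquad\varpi=\epsilon^2\mathbf 1_\Lambda+L^3m^2 .
\]
Note that $m\le\epsilon^2$ everywhere, and $m\asymp\epsilon^2$ on $\Lambda$.

\begin{lemma}\label{pot}
We have $I_2\varpi\lesssim Lm$ and $I_1\varpi\lesssim\epsilon L/(1+d/T)$.
\end{lemma}

\begin{proof}
Let $B_R$ be the ball of radius $R$ about $x$, and let $D=T^{1/2}+d(x)$. We use the identities and bounds
\[
I_jh(x)=j\int_0^\infty\Big(\int_{B_R}h\Big)\frac{dR}{R^{j+1}},
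\]
\[
\int_{D/2}^\infty\frac{\min(R,T)}{R^3}\,dR\lesssim\frac{m(x)}{\epsilon},\qquad\int_{D/2}^\infty\frac{\min(R,T)}{R^2}\,dR\lesssim\frac{L}{1+d/T}.
\]

For the first term of $\varpi$ we have $|\Lambda\cap B_R|\lesssim T^{1/2}\min(R,T)$. So the radii $R\ge D/2$ contribute $O(m)$ to $I_2$ and $O(\epsilon L/(1+d/T))$ to $I_1$. The radii $R<D/2$ contribute only if $d(x)\lesssim T^{1/2}$. Since $|\Lambda\cap B_R|\lesssim\min(R^3,R^2)$, they then contribute $O(\epsilon^2L)$ to $I_2$ and $O(\epsilon)$ to $I_1$.

For the second term we have $\int_{B_R}m^2\lesssim R^3m(x)^2$ when $R\le D/2$. For all $R$,
\[
\int_{B_R}m^2\lesssim\epsilon^2L\min(R,T).
\]
To see this, integrate in tubular coordinates on $\{d\le T/2\}$, and use $m^2\lesssim\epsilon^2T^2d^{-4}$ elsewhere. As $Dm\le\epsilon/(1+d/T)$, we obtain $I_2(m^2)\lesssim\epsilon Lm$ and $I_1(m^2)\lesssim\epsilon^2L^2/(1+d/T)$. The lemma follows because $\epsilon L^4\ll1$.
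\end{proof}

\subsection{Solving the Constraints}

Let $\mathcal X$ be the Banach space of measurable $h$ which vanish on $B$ and have $\|h\|=\sup|h|/\varpi<\infty$. The pair $(H,\pi)=(H_0,\pi_0)+\mathcal Sh$ solves \eqref{con} exactly when
\[
h=\mathcal N(h):=\mathcal Q\big((H_0,\pi_0)+\mathcal Sh\big)-\mathcal C(H_0,\pi_0).
\]
The function $\mathcal N(h)$ vanishes on $B$, because $(H,\pi)=(\bar H,\bar\pi)$ there. By \eqref{err}, $\|\mathcal N(0)\|\le C_0$ for some constant $C_0$. If $\|h\|\le2C_0$, then Lemma \ref{pot} gives
\begin{equation}\label{bounds}
|H|\lesssim\epsilon L,\qquad|W-W_0|\lesssim Lm,\qquad|W_0|\lesssim\epsilon\mathbf 1_\Lambda .
\end{equation}
For two such functions $h$ and $h'$, it follows that
\[
|\mathcal N(h)-\mathcal N(h')|\lesssim\Big((\epsilon\mathbf 1_\Lambda+Lm)Lm+\epsilon L(\epsilon\mathbf 1_\Lambda+Lm)^2\Big)\|h-h'\|\lesssim L^{-1}\varpi\,\|h-h'\| .
\]
So for large $T$, $\mathcal N$ is a contraction of the ball $\{\|h\|\le2C_0\}$. It has a fixed point $h$, and $h$ depends smoothly on $A$ as an element of $\mathcal X$.

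The kernels which produce $W$ from $h$ are homogeneous of degree $-2$ and smooth away from the origin. They map $L^\infty$ to $C^{0,1/2}$, and $C^{j,1/2}$ to $C^{j+1,1/2}$, locally, while distant sources contribute smoothly. Since $h=\mathcal N(h)$ is a smooth function of $(x,H,W)$, iteration shows that $h$, $H$ and $\pi$ are smooth. The same argument applies to their derivatives in $A$.

For fixed $T$ and large $|x|$, we have $h=O(|x|^{-4})$, $H=O(|x|^{-1})$ and $W=O(|x|^{-2})$. Repeating the iteration on rescaled dyadic annuli shows that each derivative gains a factor $|x|^{-1}$. The smallness asserted in statement \ref{m1} follows from \eqref{bounds}, and it implies completeness.

\subsection{The Data Contain No Trapped Surfaces}

We use the level sets of $\Phi=(r^2+L^2z^2)^{1/2}$ as barriers. These ellipsoids have Euclidean principal curvatures
\[
(r^2+L^4z^2)^{-1/2}\qquad\text{and}\qquad L^2\Phi^2(r^2+L^4z^2)^{-3/2} .
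\]
So their Euclidean mean curvature $\mathcal H$ satisfies
\begin{equation}\label{mc}
\mathcal H\ge\frac1{L^2|x|}\quad\text{everywhere},\qquad\mathcal H\ge\frac{L^2}{3r}\quad\text{where }|z|\le\frac r{L^2} .
\end{equation}
Let $\nu$ be their outward unit normal for $g_A$. Their outgoing null expansion is
\[
\theta=(g^{ij}-\nu^i\nu^j)\frac{\partial_i\partial_j\Phi}{|d\Phi|}+\mathcal R,\qquad\mathcal R=(g^{ij}-\nu^i\nu^j)\left(k_{ij}-\Gamma_{ij}^l\nu_l\right).
\]
The first term is $(1+o(1))\mathcal H$, because $\Phi$ is convex and $H=o(1)$.

We claim that $|\mathcal R|\lesssim Lm$. The expression $\mathcal R$ is linear in $W$, with coefficients which are smooth in $H$ and in the Euclidean normal. By \eqref{bounds}, it suffices to show that on $\Lambda$ we have $\mathcal R=O(\epsilon^2)$ when $H=0$ and $W=W_0$.

By \eqref{ring}, up to $O(\epsilon^2)$ the only components of $W_0$ are $\partial_rH_0^{aa}$ and $\pi_0^{aa}$, with $a\in\{\varphi,z\}$. These components are $O(\epsilon)$, and they are invariant under $e_z\mapsto-e_z$. Their contribution to $\mathcal R$ is therefore an even function of the angle $\vartheta$ between the normal and $e_r$. It vanishes at $\vartheta=0$, since there $\mathcal R$ involves only $\pi^{rr}$, $\partial_rH^{rr}$ and tangential derivatives of $H$. On $\Lambda$ we have $|\vartheta|\lesssim L^2\epsilon$. So the contribution is $O(L^4\epsilon^3)$, and the claim follows.

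If $d\le T/(2L^2)$, then \eqref{mc} gives $\mathcal H\gtrsim L^2\epsilon^2\gg Lm$. Otherwise $m\lesssim\epsilon L^2/(T+d)$ and $\mathcal H\ge L^{-2}(T+d)^{-1}$, so again $\mathcal H\gg Lm$. Thus $\theta>0$ on every ellipsoid.

Any closed surface $S\subset\R^3$ touches one of the ellipsoids from the inside, at a maximum of $\Phi|_S$. At that point, the null expansion of $S$ on the side of $\nu$ is at least $\theta>0$. So $S$ is not trapped. This proves Proposition \ref{glue}.

\section{The Maximal Development and the Proof of Theorem \ref{main}}\label{end}

Let $\mathcal M_A$ be the maximal development of the data of Proposition \ref{glue}. By Section \ref{cauchy}, there is an isometric embedding $\iota:\mathcal D_A\to D^+(B)\subset\mathcal M_A$.

\begin{lemma}\label{onto}
If $A\le1$, then $\iota$ is onto $D^+(B)$.
\end{lemma}

\begin{proof}
Suppose not. Follow a timelike curve from $B$ to a point of $D^+(B)$ outside the image, and let $q\in D^+(B)$ be the first point on it which is outside the image. Let $c\subset\mathcal D_A$ be the preimage of the part of the curve before $q$. By Lemma \ref{causal}, the functions $u,s,z$ converge along $c$. There are two cases.

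If $c$ has an endpoint $p\in M_A$, then $J^-(p)\cap\Sigma$ is the closure of $I^-(c)\cap\Sigma$. It is thus contained in the compact set $J^-(q)\cap\Sigma\subset B$. So $p\in\mathcal D_A$ and $\iota(p)=q$, which is a contradiction.

Otherwise $A=1$, and $(u,s,z)\to(u_*,s_0,z_0)$ with $s_0\ge1$. By Lemma \ref{pasts}, the compact set $J^-(q)$ contains the part of $\Gamma_{z_0}$ to the future of $\Sigma$. This contradicts Proposition \ref{blow}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Statement \ref{m1} is part of Proposition \ref{glue}, and \ref{m4} follows from Proposition \ref{trap}. For $A\le1$, Lemma \ref{onto} identifies $D^+(B)$ with $\mathcal D_A$, and $\Gamma$ with the part of $\Gamma_0$ in $\mathcal D_A$. By Proposition \ref{notrap}, $D^+(B)$ then contains no closed trapped surface.

If $A<1$, then $s_*=\infty$, and \eqref{sandwich} shows that $\mathcal D_A$ has compact closure in $M_A$. This proves \ref{m2}. Statements \ref{m5} and \ref{m6} follow from Propositions \ref{selfsim} and \ref{scaling} and from \eqref{sandwich}, since $1-A^2\sim2(1-A)$.

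It remains to prove \ref{m3}, so let $A=1$. By Proposition \ref{blow}, $\Gamma$ has finite length and $\K$ is unbounded along it. So $\Gamma$ is inextendible in $\mathcal M_1$, and $P=I^-(\Gamma)$ is a TIP. By Lemma \ref{causal} and its proof,
\[
P\subset\left\{s<1,\ z^2\le(u_*-u)(1-s)\right\},
\]
and the trace of $P$ is a compact subset of $\{|x|\le T+3\}\subset B$.

Let $I^-(c)\subset P$ be a TIP. Then $c\subset P$. An endpoint of $c$ in $M_1$ would belong to $\mathcal D_1$, so $c$ has no such endpoint. Hence $(u,s,z)\to(u_*,1,0)$ along $c$. By Lemma \ref{pasts}, $I^-(c)=P$. Thus $P$ is a first singularity.

Finally, consider the timelike curve
\[
(u,s,\varphi,z)=(u_*-\lambda,\ 2-\lambda,\ 0,\ 0),\qquad0<\lambda<1 .
\]
It lies in $D^+(B)$ by \eqref{sandwich}. Its past contains $P$ by Lemma \ref{pasts}. Its past also contains points with $s>1$, and these do not belong to $P$. So $D^+(B)$ contains a locally naked singularity.
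\end{proof}

\end{document}
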